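\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\prof}{\operatorname{prof}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ALG}{\mathsf{ALG}}

\title{What Iterative Algorithms Can Compute\\ on a Random Matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine exactly what first-order algorithms can achieve on a Gaussian Wigner matrix $A$. An output $x\in\R^{n\times k}$ is measured by the joint empirical law of the rows of $(x,Ax)$, which fixes the value of every objective that is an average over sites. We prove that a law is attainable if and only if it is generated by a $4k$-dimensional martingale obeying three second-moment conditions. The conditions are necessary for all algorithms making $o(n)$ adaptive matrix--vector products, with unlimited computation between products, and for all Lipschitz algorithms. They are sufficient for approximate message passing (AMP) on any Wigner matrix. A discrete version of the conditions is exact for each fixed number of rounds.

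It follows that long iterations can always be shortened. Whatever can be done with $o(n)$ iterations can be done, up to error $\eps$, with $O(k/\eps^2)$ rounds of AMP. We also obtain a Parisi-type formula for the algorithmic threshold of an arbitrary Lipschitz objective, and we prove that this threshold is computable.
\end{abstract}

\tableofcontents

\section{Introduction}

A first-order algorithm sees a symmetric matrix $A\in\R^{n\times n}$ only through products $v\mapsto Av$. It repeats two operations:
\begin{enumerate}
\item multiply one or several vectors by $A$;
\item process the results to obtain the next vectors.
\end{enumerate}
Power iteration, gradient descent, discretized Langevin dynamics and approximate message passing (AMP) are of this form. When the second operation acts coordinatewise, one speaks of a \emph{general first-order method} \cite{CMW20}.

For random $A$, a \emph{given} method run for a constant number of steps is well understood. Jones and Pesenti \cite{JP24} showed that its iterates live asymptotically in a Gaussian space indexed by trees. On that space, multiplication by $A$ acts as
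\begin{equation}\label{eq:pm}
X\longmapsto X^++X^-,
\end{equation}
where $+$ is an isometry onto the Gaussian variables and $-$ is its adjoint. They used this calculus to explain Montanari's algorithm for the Sherrington--Kirkpatrick (SK) model \cite{Mon21} as the best member of one family of iterations. They also raised the problem of long running times, and treated $n^{\Omega(1)}$ steps of one linear iteration.

Much less is known about the class as a whole. In optimization, its exact power has been found one model at a time, each with its own algorithm and its own hardness proof \cite{AMS21,HS25,HS23,HSS26}. Those hardness results apply to a number of iterations that does not grow with $n$. After many iterations a nonlinear method can be chaotic, and there is no evident reason for it to respect the same limits.

Which problems on a random matrix can first-order methods solve, and how many iterations do they need?

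\subsection{Our contributions}

We answer both questions, for all mean-field problems at once and for up to linearly many iterations.

Each site $i\in[n]$ carries a deterministic label $u_i$ from a finite set $\mathcal U\subset\R$. The labels can be ignored on a first reading. An algorithm outputs $x\in\R^{n\times k}$, with $k$ fixed. The \emph{profile} of $x$ is the empirical law
\[
\prof(x)=\frac1n\sum_{i=1}^n\delta_{(u_i,\,x_i,\,(Ax)_i)}.
\]
The profile determines the energy of $x$ in the SK model and in its Potts and vector versions. It also tells whether $x$ is an approximate local optimum, or an approximate solution of $x=F(x,Ax)$. For Gaussian $A$, the blocks between different label classes are independent rectangular Gaussian matrices, so profiles also describe perceptrons, bipartite spin glasses and multilayer networks with random weights.

\paragraph{Admissible laws.}
For random vectors, write $\ip XY=\E[XY^\top]$ and $\|X\|^2=\E|X|^2$. A \emph{Gaussian martingale} for a filtration $(\F_t)$ is an adapted process $(G_t)$ with $G_0=0$ such that $G_t-G_s$ is centered Gaussian and independent of $\F_s$ whenever $s<t$. Its final value is denoted by $G$. For a square-integrable $V$ we write $V_t=\E[V\mid\F_t]$.

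\begin{definition}[Admissible laws]\label{def:adm}
The set $\cR_\infty$ consists of the laws of the triples $(U,X,B+Z)$ obtained as follows. There is a filtration $(\F_t)_{t\in[0,1]}$, an $\F_0$-measurable label $U$, a square-integrable $V=(X,Z)\in\R^{2k}$, and a Gaussian martingale $G_t=(B_t,C_t)\in\R^{2k}$ with covariance continuous in $t$, such that
\begin{enumerate}
\item[(A1)] $\ip{G_t}{G_t}\preceq\ip{V_t}{V_t}$ for all $t$;
\item[(A2)] $\|G\|=\|V\|$;
\item[(A3)] $\ip{X-C}{G_t}=0$ for all $t$.
\end{enumerate}
For an integer $T\ge0$, the set $\cR_T$ is defined in the same way with times $t\in\{0,\dots,T+1\}$, and with (A1) replaced by $\ip{G_{t+1}}{G_{t+1}}\preceq\ip{V_t}{V_t}$ for $t\le T$.
\end{definition}

In the language of \eqref{eq:pm}, $Z$ stands for $X^-$ and $G$ stands for $V^+$. Condition (A2) reflects that $+$ is an isometry, and (A3) that $-$ is its adjoint. The computational restriction is (A1): \emph{an algorithm cannot learn the answer $V^+$ faster than it settles on the question $V$.}

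\begin{theorem}[Classification; see Theorems \ref{thm:amp} and \ref{thm:query}]
Let $T\in\{0,1,\dots,\infty\}$ and $\eps>0$. Distances are $2$-Wasserstein distances.
\begin{enumerate}[(i)]
\item Let $A$ be Gaussian. There is $\delta>0$ such that the normalized output of any algorithm making at most $\delta n$ matrix--vector products in $T$ rounds has a profile within $\eps$ of $\cR_T$, with probability at least $1-e^{-\delta n}$.
\item On any Wigner matrix, every law in $\cR_T$ is attained within $\eps$ by an AMP algorithm with at most $T$ rounds and at most $2k$ products per round.
\end{enumerate}
\end{theorem}

Part (i) assumes nothing about the computation between products. It may be discontinuous, may couple the coordinates, and may take exponential time. The same set $\cR_\infty$ also describes the algorithms that read all of $A$ but depend on it in a Lipschitz way (Theorem \ref{thm:lip}). This is the class in which algorithmic thresholds have usually been defined.

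\paragraph{Shortening long iterations.}
Conditions (A1)--(A3) survive any change of clock. If time is measured by the variance of $G_t$, the original running time disappears.

\begin{theorem}[Speed-up; see Theorems \ref{thm:speed}, \ref{thm:amp} and \ref{thm:query}]
Suppose that an algorithm makes $o(n)$ products with a Gaussian matrix, and that the profile of its normalized output converges to $\mu$. Then $\mu$ is attained within $\eps$ by an AMP algorithm with $O(k/\eps^2)$ rounds. The implied constant is absolute.
\end{theorem}

Some laws require $\Omega(1/\eps)$ rounds. The range $o(n)$ has the right order, since with $n$ products one can find vectors whose profiles are far from $\cR_\infty$ (Section \ref{sec:gap}).

\paragraph{The algorithmic threshold.}
Consider maximizing $\frac1n\sum_i\psi(u_i,x_i,(Ax)_i)$ over spins $x_i$ in a compact set. We assume only a Lipschitz condition on $\psi$, with no convexity or symmetry.

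\begin{theorem}[See Theorems \ref{thm:threshold}, \ref{thm:formula} and \ref{thm:computable}]
The best value attainable in $T$ rounds is
\[
\ALG_T=\sup_\sigma\inf_\lambda\mathsf P(\sigma,\lambda),
\]
where $\sigma$ and $\lambda$ are lists of $O(T)$ matrices of size at most $2k$, and $\mathsf P$ is given by an explicit Parisi-type recursion. The best value attainable with $o(n)$ products is $\ALG_\infty=\ALG_T+O(\sqrt{k/T})$. A single algorithm computes $\ALG_\infty$ to any precision, given $\psi$ and a finite spin set.
\end{theorem}

\paragraph{Conclusion.}
The calculus \eqref{eq:pm} describes single algorithms in an infinite-dimensional space. For deciding what \emph{some} algorithm can do, the four vectors $X,X^-,X^+,(X^-)^+$ are enough.

The results have limits. We treat matrices without a planted signal, and we make no claim about all polynomial-time algorithms. The impossibility results are for Gaussian entries. Part (i) above is false for sign matrices, since one product with $(2,4,\dots,2^n)$ reveals such a matrix. Finally, we do not know the exact order of the number of rounds between $1/\eps$ and $1/\eps^2$.

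\subsection{Related work}

\paragraph{Comparison with prior work.}
The closest result is due to Huang, Sellke and Sun \cite{HSS26}. For a rectangular Gaussian matrix $M$ and one vector $x$ on the sphere or the cube, they characterize the empirical laws of $Mx$ that Lipschitz algorithms can produce. Their answer is a stochastic control problem, and their hardness proof uses the branching overlap gap property. Montanari and Zhou \cite{MZ24,MZ26} describe what a two-stage AMP attains for several projections and for empirical risk minimization.

Our setting contains that of \cite{HSS26}, as the case of two labels. Beyond it, we treat any number of vectors, the joint law of $x$ and $Ax$ on a common index set, linearly many iterations, and each finite number of rounds. Our proofs do not use overlap gaps. Holding back part of an answer, as we do in Lemma \ref{lem:real}, plays a role similar to the gradual revelation of the disorder in \cite{HSS26}. We are not aware of an earlier general speed-up or computability theorem.

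\paragraph{Spin glass optimization.}
Incremental algorithms go back to Subag \cite{Sub21} and Montanari \cite{Mon21}. El Alaoui, Montanari and Sellke \cite{AMS21} optimized over incremental AMP by a duality between martingale control and a Parisi functional, and Section \ref{sec:formula} follows that pattern. Huang and Sellke proved matching Lipschitz hardness for even mixed $p$-spin models \cite{HS25} and for multi-species spherical models \cite{HS23}. These works include tensors of order at least three, which we do not treat.

\paragraph{Estimation.}
For recovering a planted signal, the optimal $T$-step first-order method is Bayes AMP \cite{CMW20}, and AMP is also optimal among low-degree polynomials \cite{MW22,Li26,FJSW26}. In that setting the posterior mean singles out the best nonlinearity. In optimization there is no such canonical choice.

\paragraph{Long iterations and matrix--vector queries.}
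State evolution \cite{Bol14,BM11} has been extended to a growing number of steps under regularity or stability assumptions on the iteration \cite{RV18,LFW23,Ree25}. Lemma \ref{lem:calculus} is a form of Bolthausen's conditioning argument \cite{Bol14}, and it is close to the coupling of Reeves \cite{Ree25}. Conditioning was applied to arbitrary adaptive queries by Simchowitz, El Alaoui and Recht \cite{SER18}, for eigenvector computation.

\subsection{Organization of the paper}

Section \ref{sec:prelim} fixes notation. Section \ref{sec:adm} gives examples and basic properties of admissible laws. Section \ref{sec:short} turns admissible laws into short iterations, and Section \ref{sec:long} shows that long iterations produce admissible laws. Section \ref{sec:alg} treats optimization. Appendix \ref{app} contains three deferred proofs.

\section{Preliminaries}\label{sec:prelim}

For matrices with $n$ rows we write $\ip xy=\frac1nx^\top y$ and $\|x\|^2=\tr\ip xx$. This agrees with the notation for random vectors, applied to a uniformly random row. The Euclidean, Frobenius and operator norms are $|\cdot|$, $\|\cdot\|_F$ and $\|\cdot\|_{\rm op}$, and $W_2$ is the Wasserstein distance. The letter $K$ denotes absolute constants, which may change from line to line. Probability spaces are extended by independent randomness when needed. The empirical law of the labels is assumed to converge to a law $\rho$.

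A \emph{Wigner matrix} is symmetric, with independent centered entries on and above the diagonal. The variables $\sqrt nA_{ij}$ have one fixed subgaussian law of variance $1$ for $i<j$, and one fixed subgaussian law for $i=j$. The \emph{GOE} is the Gaussian case with diagonal variance $2/n$.

\begin{definition}[Query algorithm]
In each of $T$ rounds, a query algorithm submits finitely many vectors and receives their products with $A$. It then outputs $x\in\R^{n\times k}$ with $\|x\|\le1$. All its choices are measurable functions of its internal randomness and of the answers in earlier rounds. The case $T=\infty$ means that the number of rounds is unrestricted.
\end{definition}

We use AMP in orthonormal coordinates. Let $U\sim\rho$, and let $\omega$ and $\xi_t\in\R^{d_t}$, $0\le t\le T$, be standard Gaussian vectors, all independent. Let $f_t$ be Lipschitz functions such that the coordinates of all the vectors $q_t=f_t(U,\omega,\xi_0,\dots,\xi_{t-1})\in\R^{d_t}$ together form an orthonormal family in $L^2$. Let $\boldsymbol\omega$ have $n$ independent rows distributed as $\omega$. The associated \emph{AMP algorithm} is
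\begin{equation}\label{eq:amp}
q^t=f_t(u,\boldsymbol\omega,g^0,\dots,g^{t-1}),\qquad g^t=Aq^t-\sum_{s<t}q^s\ip{\xi_s}{q_t},
\end{equation}
with $f_t$ applied to each row. Its output is $x=\sum_{t\le T}q^t\alpha_t$ for fixed matrices $\alpha_t$. Computing $x$ takes $T$ rounds. The \emph{width} is $\max_{t<T}d_t$.

\begin{lemma}[State evolution {\cite[Theorem 2.4]{WZF24}}]\label{lem:se}
For a Wigner matrix, the empirical law of the rows of $(u,\boldsymbol\omega,g^0,\dots,g^T)$ converges almost surely in $W_2$ to the law of $(U,\omega,\xi_0,\dots,\xi_T)$.
\end{lemma}

To match the cited statement, process the columns one at a time. The state evolution covariance is the identity, and the coefficients in \eqref{eq:amp} are the usual Onsager coefficients by Gaussian integration by parts.

\section{Admissible Laws}\label{sec:adm}

\subsection{Two examples}\label{sec:examples}

\paragraph{Montanari's algorithm.}
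Let $k=1$, let $(B_t)$ be a Brownian motion, and let $(\phi_t)$ be progressively measurable with $\E\phi_t^2=1$. Put $\chi_t=\E\phi_t$ and
\[
X=\int_0^1\phi_t\,dB_t,\qquad Z=\int_0^1\chi_t\phi_t\,dB_t,\qquad C_t=\int_0^t\chi_s\,dB_s.
\]
Then (A1) holds with equality, and (A2) and (A3) hold. The energy is $\E[X(B+Z)]=2\int_0^1\chi_t\,dt$. This is the control problem in \cite[Section 5.5]{JP24}.

\paragraph{Eigenvectors.}
Let $|\ell|\le2$, and let $B_t,C_t$ be Brownian motions with correlation $\ell/2$. Put $X=C$ and $Z=\ell C-B$. The three conditions hold, and $B+Z=\ell X$. So approximate eigenvectors are admissible throughout the spectrum. In the first example $\|B+Z\|^2=1+3\int\chi_t^2\,dt\ge1$. Thus the case $\ell=0$ shows that the first family does not exhaust $\cR_\infty$.

\subsection{Properties of admissible laws}

By (A1) we have $\ip GG\preceq\ip VV$, and by (A2) the traces agree. Together with (A3) this gives
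\begin{equation}\label{eq:basic}
\ip GG=\ip VV,\qquad \|B\|=\|X\|,\qquad\|Z\|=\|C\|\le\|X\|.
\end{equation}
For finite $T$ the same argument shows $V=V_T$. Subtracting (A1) from \eqref{eq:basic}, and using (A3), we get
\begin{equation}\label{eq:tail}
\ip{V-V_t}{V-V_t}\preceq\ip{G-G_t}{G-G_t},\qquad \|C-C_t\|^2=\E[(X-X_t)\cdot(C-C_t)].
\end{equation}
For finite $T$, the first inequality holds with $G_{t+1}$ in place of $G_t$.

\begin{lemma}\label{lem:closed}
The sets $\cR_0\subseteq\cR_1\subseteq\dots\subseteq\cR_\infty$ are nested and closed in $W_2$.
\end{lemma}

The proof is in Appendix \ref{app:closed}.

\subsection{Gaussian dynamics}

The next definition keeps the features of the tree space of \cite{JP24} that we need.

\begin{definition}
A \emph{$T$-round Gaussian dynamic} consists of:
\begin{itemize}
\item a filtration $\F_0,\dots,\F_{T+1}$ and an $\F_0$-measurable label $U$;
\item mutually orthogonal finite-dimensional spaces $\cK_t\subset L^2(\F_t)$ for $0\le t\le T$;
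\item a linear isometry $+$ from $\cK=\bigoplus_t\cK_t$ into $L^2$, such that $\cK_t^+$ is a centered Gaussian space which is $\F_{t+1}$-measurable and independent of $\F_t$.
\end{itemize}
The adjoint of $+$ is denoted by $-:L^2\to\cK$. An \emph{output} is a vector $X\in\cK^k$, and its \emph{result} is the law of $(U,X,X^++X^-)$. The width is $\max_{t<T}\dim\cK_t$.
\end{definition}

The space $\cK_t$ holds the questions of one round, and $\cK_t^+$ holds the answers. The last space $\cK_T$ serves only to evaluate $Ax$.

\begin{lemma}\label{lem:dyn}
Every result of a $T$-round dynamic lies in $\cR_T$. Moreover, any $X'\in L^2(\F_T)^k$ becomes an output after enlarging $\cK_T$. Replacing an output $X$ by $X'$ changes $X^++X^-$ by at most $2\|X-X'\|$.
\end{lemma}

\begin{proof}
Put $V=(X,X^-)$ and $G_{t+1}=(P_tV)^+$, where $P_t$ is the projection onto $\cK_0\oplus\dots\oplus\cK_t$. This space lies in $L^2(\F_t)$, which gives (A1). The isometry gives (A2). The vector $C=(X^-)^+$ is the projection of $X$ onto $\cK^+$, which gives (A3).

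For the second statement, add to $\cK_T$ the components of $X'$ orthogonal to $\cK$, and map them isometrically to new independent Gaussians placed in $\F_{T+1}$. This does not change $X^+$ or $X^-$. Both operators have norm at most $1$.
\end{proof}

\section{From Admissible Laws to $O(1)$ Iterations}\label{sec:short}

\begin{itemize}
\item In Section \ref{sec:real}, we turn approximate solutions of (A1)--(A3) into exact dynamics.
\item In Section \ref{sec:speed}, we deduce the speed-up theorem.
\item In Section \ref{sec:toamp}, we implement dynamics by AMP.
\end{itemize}

\subsection{The realization lemma}\label{sec:real}

\begin{definition}
A \emph{$T$-step certificate with defect $\eta$} consists of $(\F_t)$, $U$, $V$ and $(G_t)$ as in the definition of $\cR_T$, with the three conditions weakened to
\[
\ip{G_{t+1}}{G_{t+1}}\preceq\ip{V_t}{V_t}+\eta I\quad(t\le T),\qquad \|V\|^2\le\|G\|^2+\eta,\qquad\|\Pi X-C\|^2\le\eta.
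\]
Here $\Pi$ is the projection onto the span of the coordinates of $G_1,\dots,G_{T+1}$.
\end{definition}

Defect $0$ is exactly the definition of $\cR_T$. The following lemma is used in every main proof.

\begin{lemma}[Realization]\label{lem:real}
Given a $T$-step certificate with defect $\eta$, an extension of its probability space carries a $T$-round dynamic of width at most $2k$, with the same label and with an output $X'$, such that
\[
\|X'-X\|+\|X'^{+}+X'^{-}-(B+Z)\|\le K\sqrt{k\eta}.
\]
In particular, $\cR_T$ is exactly the set of results of $T$-round dynamics.
\end{lemma}

The dynamic asks for the increments of $V_t$. The answers then arrive sooner than $(G_t)$ prescribes. So each site stores the surplus in a variable $H_t$ and releases it later.

\begin{proof}
Put $\Gamma_t=\ip{G_t}{G_t}$, $Q_t=\ip{V_t}{V_t}+\eta I$ for $0\le t\le T$, and $Q_{-1}=0$. Both sequences increase, and $\Gamma_{t+1}\preceq Q_t$.

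\emph{Step 1: a Gaussian construction.} On an auxiliary space we build jointly Gaussian centered vectors $G_t,H_t,W_t$, starting from $G_0=H_0=0$. We maintain that $H_t$ is independent of $G_{\le t}$ and has covariance $Q_{t-1}-\Gamma_t$.

Draw $W_t\sim\cN(0,Q_t-Q_{t-1})$ independently of everything built so far. Then $H_t+W_t$ is independent of $G_{\le t}$, and its covariance is
\[
Q_t-\Gamma_t=(\Gamma_{t+1}-\Gamma_t)+(Q_t-\Gamma_{t+1}).
\]
Both summands are positive semidefinite. Using fresh noise, split $H_t+W_t$ into two independent Gaussian vectors with these covariances, and call them $G_{t+1}-G_t$ and $H_{t+1}$. They are jointly independent of $G_{\le t}$. This continues the induction. It also shows that $(G_t)$ has the same law as the given martingale, and that $\sum_{t\le T}W_t=G+H_{T+1}$.

\emph{Step 2: transfer to the given space.} By joint Gaussianity, $(H_t)$ is a linear function of the path $(G_t)$ plus an independent centered Gaussian vector $N$. Define $(H_t)$ on the given space by the same formula, with $N$ independent of everything else, and put $W_t=G_{t+1}+H_{t+1}-G_t-H_t$. Let $\omega\sim\cN(0,I_{2k})$ be a further independent vector, and set
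\[
\F'_t=\F_t\vee\sigma(\omega,H_0,\dots,H_t).
\]
The paths of $G$ and $H$ are functions of $G_{\le t}$, the later increments of $G$, and $N$. The last two are jointly independent of $\F_t\vee\sigma(\omega)$. Hence the paths are conditionally independent of $\F_t\vee\sigma(\omega)$ given $G_{\le t}$. The law of $W_t$ given $\F'_t$ is therefore its law given $(G_{\le t},H_{\le t})$. By Step 1, $W_t$ is independent of $\F'_t$. It is also $\F'_{t+1}$-measurable.

\emph{Step 3: the dynamic.} Put $V'_t=V_t+\sqrt\eta\,\omega$ for $0\le t\le T$, and $V'_{-1}=0$. Let $\cK_t$ be spanned by the coordinates of $V'_t-V'_{t-1}$. These spaces are orthogonal, and this increment has Gram matrix $Q_t-Q_{t-1}$. So $(V'_t-V'_{t-1})^+=W_t$ defines a dynamic for $(\F'_t)$. Write $V'_T=(X',Z')$. Then $(V'_T)^+=G+H_{T+1}$, and
\[
\|H_{T+1}\|^2+\|V-V_T\|^2=\|V\|^2-\|G\|^2+2k\eta\le(2k+1)\eta.
\]
Thus $X',Z',X'^+,Z'^+$ are within $K\sqrt{k\eta}$ of $X,Z,B,C$ respectively.

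It remains to compare $X'^-$ with $Z'$. Let $P$ be the projection onto $\cK^+$. The vector $X'-\Pi X_T$ is orthogonal to all $G_t$ and to $N$, hence to $\cK^+$. Therefore
\[
\|X'^--Z'\|=\|PX'-Z'^+\|=\|P(\Pi X_T-Z'^+)\|\le\|X_T-X\|+\|\Pi X-C\|+\|C-Z'^+\|,
\]
which is at most $K\sqrt{k\eta}$. The last assertion follows from the case $\eta=0$ and Lemma \ref{lem:dyn}.
\end{proof}

The use of a covariance ordering to produce a causal map is reminiscent of interpolation in nest algebras \cite{Lan69}.

\subsection{The speed-up theorem}\label{sec:speed}

\begin{theorem}\label{thm:speed}
If $\mu\in\cR_\infty$ has $\|X\|\le1$, then $W_2(\mu,\cR_T)\le K\sqrt{k/(T+1)}$ for all $T$. For $k=1$, some such $\mu$ has $W_2(\mu,\cR_T)\ge1/(T+2)$ for all $T$.
\end{theorem}

\begin{proof}
By \eqref{eq:basic}, $\|G\|^2\le2$. By continuity there are times $0=s_0\le\dots\le s_{T+1}=1$ with $\|G_{s_{t+1}}-G_{s_t}\|^2\le2/(T+1)$. Restricting to these times gives a $T$-step certificate with defect $2/(T+1)$. Now apply Lemmas \ref{lem:real} and \ref{lem:dyn}.

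For the lower bound, consider any law in $\cR_T$ and put $Y=B+Z$. By \eqref{eq:tail}, for $t\le T$,
\[
\|Z-Z_t\|\le\|C-C_t\|\le\|X-X_t\|\le\|B-B_{t+1}\|.
\]
Hence $\|B-B_t\|\le\|Y\|+\|B-B_{t+1}\|$. Summing over $t$ gives $\|X\|=\|B\|\le(T+1)\|Y\|$. Let $\mu$ be the eigenvector law with $\ell=0$ from Section \ref{sec:examples}. A law within $\eps$ of $\mu$ has $\|X\|\ge1-\eps$ and $\|Y\|\le\eps$, so $\eps\ge1/(T+2)$.
\end{proof}

\subsection{Implementation by AMP}\label{sec:toamp}

\begin{theorem}\label{thm:amp}
Let $T\le\infty$, let $\mu\in\cR_T$ have label law $\rho$, and let $\eps>0$. There is an AMP algorithm of width at most $2k$, with at most $T$ rounds, such that $\limsup_nW_2(\prof(x),\mu)\le\eps$ almost surely for every Wigner matrix. If $T=\infty$ and $\|X\|\le1$, then $Kk/\eps^2$ rounds suffice.
\end{theorem}

\begin{proof}
By rescaling and Theorem \ref{thm:speed}, it suffices to treat finite $T$. By Lemma \ref{lem:real}, $\mu$ is the result of a dynamic of width at most $2k$. Let $q_t$ list an orthonormal basis of $\cK_t$, and put $\xi_t=q_t^+$. Writing $X=\sum_t\alpha_t^\top q_t$, we have
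\begin{equation}\label{eq:coords}
X^++X^-=\sum_t\alpha_t^\top\xi_t+\sum_t\ip X{\xi_t}q_t.
\end{equation}
Each $\xi_t$ is standard Gaussian and independent of $(U,q_{\le t},\xi_{<t})$. Sample each $q_t$ from its conditional law given $(U,q_{<t},\xi_{<t})$, using a fresh Gaussian seed. This preserves the joint law, and it gives $q_t=f_t(U,\omega,\xi_{<t})$ with $f_t$ measurable and with $U,\omega,\xi_0,\dots,\xi_T$ independent.

Approximate the $f_t$ in $L^2$ by Lipschitz functions, and restore orthonormality by Gram--Schmidt in increasing order of $t$. This keeps the Lipschitz property and the list of arguments of each $f_t$. It changes $X$ and \eqref{eq:coords} by an arbitrarily small amount in $L^2$.

Now run \eqref{eq:amp}. Its output satisfies $Ax=\sum_t\big(g^t+\sum_{s<t}q^s\ip{\xi_s}{q_t}\big)\alpha_t$. Since $\ip{\xi_s}{q_t}=0$ for $s\ge t$, Lemma \ref{lem:se} shows that $\prof(x)$ converges to the joint law of $U$, $X$ and \eqref{eq:coords}.
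\end{proof}

\section{Analyzing Linearly Many Iterations}\label{sec:long}

\begin{theorem}\label{thm:query}
Let $A$ be a GOE matrix, $T\le\infty$ and $\eps>0$. There is $\delta=\delta(k,T,\eps)>0$ such that, for all large $n$, every $T$-round query algorithm with at most $\delta n$ queries satisfies
\[
\Pr\big(W_2(\prof(x),\cR_T)>\eps\big)\le e^{-\delta n}.
\]
\end{theorem}

Since $\cR_T$ is closed, every limiting profile of an algorithm with $o(n)$ queries lies in $\cR_T$. The proof does not follow the trajectory step by step.
\begin{itemize}
\item In Section \ref{sec:calc}, we show that \eqref{eq:pm} holds in operator norm on the span of the queries.
\item In Section \ref{sec:blocks}, we cut the run into boundedly many blocks and keep $2k$ directions from each. The choice of directions depends on the future, but there are few enough choices for a union bound.
\item In Section \ref{sec:lip}, we state the analogue for Lipschitz algorithms.
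\end{itemize}

We first put the algorithm in a standard form. For finite $T$, pad every round to $\lfloor\delta n\rfloor$ queries. For $T=\infty$, pad the total to this number and ask one query per round. Add a last round consisting of the $k$ columns of $x$. Apply Gram--Schmidt, replacing a linearly dependent query by any new direction. The queries now form a matrix $v=(v_1,\dots,v_M)$ with $\ip vv=I_M$ and $x=v\ip vx$. The rounds are deterministic intervals of $[M]$, and $M/n$ is as small as we wish.

\subsection{The operators $+$ and $-$ on a space of linear dimension}\label{sec:calc}

\begin{lemma}\label{lem:calculus}
There are a filtration $\cH_0,\dots,\cH_M$ and vectors $g=(g_1,\dots,g_M)$ with the following properties.
\begin{enumerate}[(i)]
\item The vector $g_s$ is $\cH_s$-measurable, has law $\cN(0,I_n)$, and is independent of $\cH_{s-1}$. All queries in the round containing $s$ are $\cH_{s-1}$-measurable.
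\item For each $\theta>0$ there is $c>0$ such that, if $M\le cn$ and $n$ is large, then with probability at least $1-e^{-cn}$,
\begin{equation}\label{eq:good}
\|\ip gg-I_M\|_{\rm op}\le\theta,\qquad Av=g+v\ip gv+vE\quad\text{with }\|E\|_{\rm op}\le\theta.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta$ be an upper triangular $M\times M$ matrix of fresh independent standard Gaussians. Let $\cH_s$ be generated by the internal randomness, $Av_1,\dots,Av_s$, and the first $s$ columns of $\zeta$. Let $P_s^\perp$ be the projection onto the orthogonal complement of $v_1,\dots,v_s$.

Given $\cH_{s-1}$, the compression $P_{s-1}^\perp AP_{s-1}^\perp$ is distributed as the same compression of a fresh GOE matrix. This follows by induction, because the GOE is orthogonally invariant and its first row is independent of the remaining block. So, given $\cH_{s-1}$, we have $P_s^\perp Av_s\sim\cN(0,P_s^\perp)$ and $\ip{v_s}{Av_s}\sim\cN(0,2/n)$. The vectors
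\[
g_s=P_s^\perp Av_s+n^{-1/2}\sum_{r\le s}\zeta_{rs}v_r
\]
therefore satisfy (i).

For $r<s$, symmetry of $A$ gives $\ip{v_r}{Av_s}=\ip{g_r}{v_s}$. For $r\ge s$, we have $\ip{g_r}{v_s}=n^{-1/2}\zeta_{sr}$. Substituting into $Av_s=P_s^\perp Av_s+\sum_{r\le s}v_r\ip{v_r}{Av_s}$ gives the identity in \eqref{eq:good}, with
\[
E=\operatorname{diag}\big(\ip{v_s}{Av_s}\big)-n^{-1/2}(\zeta+\zeta^\top).
\]
We have $\E\|\zeta\|_{\rm op}\le2\sqrt M$, by comparison with a full Gaussian matrix. The two norm bounds now follow from Gaussian concentration and the standard bounds on the extreme singular values of the $n\times M$ Gaussian matrix $g$.
\end{proof}

\subsection{Compressing the run into blocks}\label{sec:blocks}

For a partition $\cP$ of $[n]$ and $\xi\in\R^{n\times d}$, define
\[
\Delta(\cP,\xi)^2=\sum_{S\in\cP}\frac{|S|}n\,W_2\Big(\frac1{|S|}\sum_{i\in S}\delta_{\xi_i},\ \cN(0,I_d)\Big)^2.
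\]

\begin{lemma}\label{lem:cells}
Let $\cP$ be a fixed partition with at most $n/\log n$ cells, and let $\xi$ have independent standard Gaussian entries. For $n\ge n_0(d,\theta)$, we have $\Pr(\Delta(\cP,\xi)>\theta)\le e^{-\theta^2n/8}$.
\end{lemma}

\begin{proof}
Let $w(m)$ be the mean squared $W_2$ distance between $\cN(0,I_d)$ and the empirical law of $m$ samples from it. Then $w(m)\le2d$ and $w(m)\to0$. For every $L$, we have $\E\Delta^2\le\sup_{m>L}w(m)+2dL/\log n$. Hence $\E\Delta\le\theta/2$ for large $n$. The function $\Delta$ is $n^{-1/2}$-Lipschitz in $\xi$, so Gaussian concentration applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:query}]
We treat both cases together. If the number of rounds $T$ is finite, put $\eta=0$. If it is unrestricted, let $T$ from now on denote a large integer depending on $k$ and $\eps$, and put $\eta=6/T$. Let $\theta\in(0,1)$ be small. Constants in $O(\cdot)$ depend only on $k$ and $T$. We show that, with the stated probability,
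\begin{equation}\label{eq:goal}
W_2(\prof(x),\cR_T)\le K\sqrt{k\eta}+O(\sqrt\theta).
\end{equation}
This suffices, since $\cR_T\subseteq\cR_\infty$.

\emph{Step 1: a union bound.} A \emph{design} is a division of $[M]$ into consecutive, possibly empty blocks $S_0,\dots,S_T$, together with a frame for each block. The frame $e_t\in\R^{M\times d_t}$ has $d_t=\min(2k,|S_t|)$ orthonormal columns supported on $S_t$. A block is \emph{simple} if it lies within one round.

For a fixed design, put $q_t=ve_t$ and $\xi_t=ge_t$. Let $\cP_t$ be the partition of the sites $i\in[n]$ according to $u_i$ and the following rows, rounded to the grid of mesh $\theta$:
\begin{itemize}
\item the $i$-th rows of $q_s$ and $\xi_s$, for all $s<t$;
\item the $i$-th row of $q_t$, if $t\le T$ and $S_t$ is simple.
\end{itemize}
Then $\cP_{t+1}$ refines $\cP_t$. By Lemma \ref{lem:calculus}(i), $\xi_t$ is a standard Gaussian matrix independent of $\cP_t$.

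On the event \eqref{eq:good}, the $O(1)$ columns that define $\cP_t$ have $\|\cdot\|\le2$. So only $O(n/\log^2n)$ sites have an entry larger than $\log n$ in absolute value, and the other sites fill polylogarithmically many cells. Hence $\cP_t$ has at most $n/\log n$ cells for large $n$, and Lemma \ref{lem:cells} applies.

For each division into blocks, fix a $\theta$-net of the frames of each block in Frobenius norm. This gives at most $(M+1)^T(3\sqrt{2k}/\theta)^{2kM}$ designs. If $\delta$ is small enough, then with probability at least $1-e^{-\delta n}$ the event \eqref{eq:good} holds and
\begin{equation}\label{eq:indep}
\Delta(\cP_t,\xi_t)\le\theta\quad\text{for all $t\le T$ and all designs in the net.}
\end{equation}
Fix an outcome in this event.

\emph{Step 2: the design adapted to the output.} Put $a=(\ip vx,\ip gx)\in\R^{M\times2k}$. Then $\|a\|_F^2\le3$. Write $va=(x,z)$, and let $b$ be the first $k$ columns of $ga$. By \eqref{eq:good},
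\begin{equation}\label{eq:axbz}
\|Ax-b-z\|\le\theta.
\end{equation}
The \emph{weight} of a block is the sum of the squared norms of the corresponding rows of $a$. We choose blocks that are each simple or of weight at most $\eta$. With finitely many rounds, take the $T+1$ rounds themselves. Otherwise proceed from left to right, each time taking the longest interval of weight at most $\eta$, or a single index if there is none. Any two consecutive blocks weigh more than $\eta=6/T$ together, so at most $T+1$ blocks are used.

Let $a_t$ be $a$ with the rows outside $S_t$ set to zero. Its rank is at most $d_t$, so $a_t=e_t^*\alpha_t$ for a frame $e_t^*$ and $\alpha_t=(e_t^*)^\top a$. Let $e_t$ be a net point within $\theta$ of $e^*_t$. We use this design from now on.

\emph{Step 3: a certificate.} Let $\iota$ be a uniformly random site. In each cell of $\cP_t$, couple the rounded row $\xi_{t,\iota}$ optimally with a standard Gaussian vector. Sample $\tilde\xi_t$ from this coupling, given the cell and the rounded row, using fresh randomness. By \eqref{eq:indep}, $\|\tilde\xi_t-\xi_{t,\iota}\|=O(\theta)$, and hence
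\begin{equation}\label{eq:close}
\|\tilde\xi_t-(ge_t^*)_\iota\|=O(\theta).
\end{equation}
Let $\F_t$ be generated by the $\cP_t$-cell of $\iota$ and by $\tilde\xi_0,\dots,\tilde\xi_{t-1}$. These earlier vectors depend on $\iota$ only through its $\cP_t$-cell. So $\tilde\xi_t$ is standard Gaussian given $\F_t$. Define
\[
U=u_\iota,\qquad V=(va)_\iota,\qquad G_{t+1}=\sum_{s\le t}\alpha_s^\top\tilde\xi_s.
\]
Then $(G_t)$ is a Gaussian martingale with $\ip{G_{t+1}}{G_{t+1}}=\sum_{s\le t}a_s^\top a_s$. In particular $\|G\|=\|V\|$.

To check the covariance condition, let $D$ be the sum of $(va_s)_\iota$ over $s\le t$, with the term $s=t$ omitted if $S_t$ is not simple. By the definition of $\cP_t$, the vector $D$ is within $O(\theta)$ of an $\F_t$-measurable vector. Also $\ip VD=\ip DD$. Expanding $\ip{V_t-D}{V_t-D}\succeq0$ gives
\[
\ip{V_t}{V_t}\succeq\ip DD-O(\theta)I\succeq\ip{G_{t+1}}{G_{t+1}}-(\eta+O(\theta))I.
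\]

To check the last condition, note that $\ip{\tilde\xi_t}C$ consists of the last $k$ columns of $\alpha_t$, which are $\ip{ge_t^*}x$. By \eqref{eq:close} this equals $\ip{\tilde\xi_t}X+O(\theta)$. So the projection of $X-C$ onto the span of all the $\tilde\xi_t$ has norm $O(\theta)$. That span contains the range of $\Pi$, and therefore $\|\Pi X-C\|=O(\theta)$.

We have built a certificate with defect $\eta+O(\theta)$. By \eqref{eq:axbz} and \eqref{eq:close}, the law of $(U,X,B+Z)$ is within $O(\theta)$ of $\prof(x)$. Lemmas \ref{lem:real} and \ref{lem:dyn} give \eqref{eq:goal}.
\end{proof}

\subsection{Lipschitz algorithms}\label{sec:lip}

\begin{theorem}\label{thm:lip}
Let $A$ be a GOE matrix. Let $f=f_n$ take values in $\R^{n\times k}$ and satisfy $\|f\|\le1$ and $\|f(A)-f(A')\|\le L\|A-A'\|_F$, with $L$ independent of $n$. Then $W_2(\E\prof(f(A)),\cR_\infty)\to0$. In particular, if $\prof(f(A))\to\mu$ in probability in $W_2$, then $\mu\in\cR_\infty$.
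\end{theorem}

The proof is in Appendix \ref{app:lip}. The last statement extends to randomized algorithms by fixing a good seed for each $n$. Conversely, the output of \eqref{eq:amp} is Lipschitz on $\{\|A\|_{\rm op}\le3\}$, and it extends to all $A$ by Kirszbraun's theorem. So Lipschitz algorithms and algorithms with $o(n)$ queries can approximate the same laws.

\section{The Algorithmic Threshold}\label{sec:alg}

Let $\Sigma$ be a nonempty compact subset of the unit ball of $\R^k$. Let $\psi:\mathcal U\times\Sigma\times\R^k\to\R$ satisfy, after rescaling,
\begin{equation}\label{eq:psi}
|\psi(u,x,0)|\le1,\qquad|\psi(u,x,y)-\psi(u,x',y')|\le|y-y'|+(1+|y|)\,|x-x'|.
\end{equation}
The SK model is the case $\Sigma=\{\pm1\}$ and $\psi=xy$. The \emph{value} of $x\in\Sigma^n$ is $\int\psi\,d\prof(x)$. Define
\[
\ALG_T=\sup\big\{\E\,\psi(U,X,Y):\ \mathrm{Law}(U,X,Y)\in\cR_T,\ U\sim\rho,\ X\in\Sigma\text{ a.s.}\big\}.
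\]

\subsection{The optimal value}

\begin{lemma}\label{lem:round}
A $T$-step certificate with defect $\eta$, $U\sim\rho$, $X\in\Sigma$ and $\|G\|^2\le2$ satisfies $\E\,\psi(U,X,B+Z)\le\ALG_T+K\sqrt{k\eta}$.
\end{lemma}

\begin{proof}
We have $\|B+Z\|\le\sqrt2+\sqrt{2+\eta}$, and $|\ALG_T|\le3$ by \eqref{eq:basic}. This settles the case $\eta>1$. For $\eta\le1$, apply Lemma \ref{lem:real}. Then use Lemma \ref{lem:dyn} to replace $X'$ by a nearest point of $\Sigma$, which moves it by at most $\|X'-X\|$. Conclude by \eqref{eq:psi} and Cauchy--Schwarz.
\end{proof}

\begin{theorem}\label{thm:threshold}
Let $T\le\infty$ and $\eps>0$.
\begin{enumerate}[(i)]
\item For the GOE there is $\delta>0$ such that, for large $n$, a $T$-round algorithm with at most $\delta n$ queries finds $x\in\Sigma^n$ of value above $\ALG_T+\eps$ with probability at most $e^{-\delta n}$.
\item For every Wigner matrix, an AMP algorithm with at most $T$ rounds, followed by rounding each row, has value at least $\ALG_T-\eps$ for all large $n$, almost surely.
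\item For $1\le T<\infty$, we have $0\le\ALG_\infty-\ALG_T\le K\sqrt{k/T}$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (iii), apply Lemma \ref{lem:round} to the certificate in the proof of Theorem \ref{thm:speed}. For (ii), apply Theorem \ref{thm:amp} to a nearly optimal law and round each row to a nearest point of $\Sigma$. This moves $x$ little, and it moves $Ax$ little because $\|A\|_{\rm op}\le3$ for large $n$.

For (i), fix $\eps'>0$. By \eqref{eq:goal} and Lemma \ref{lem:real}, with the required probability $\prof(x)$ is within $\eps'$ of the result of a dynamic with at most $T$ rounds. Round its output to $\Sigma$ by Lemma \ref{lem:dyn}. Its label law is within $O(\eps'^2)+o(1)$ of $\rho$ in total variation, and we correct it using independent randomness added to $\F_0$. By \eqref{eq:psi}, the value changes by $O(\eps')+o(1)$ in total, with constants depending on $\mathcal U$. The new law is a competitor for $\ALG_T$.
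\end{proof}

\subsection{A Parisi-type formula}\label{sec:formula}

Fix a finite $T$. Let $\sigma=(\sigma_1,\dots,\sigma_{T+1})$ range over lists of $2k\times2k$ matrices with $\sum_t\|\sigma_t\|_F^2\le2$. Write $\beta_t$ and $\gamma_t$ for the top and bottom $k$ rows of $\sigma_t$, and put $\Gamma_t=\sum_{s\le t}\sigma_s\sigma_s^\top$.

Let $\lambda=(\Lambda_0,\dots,\Lambda_T,N_1,\dots,N_{T+1})$. Here $N_t\in\R^{k\times2k}$, the $\Lambda_t$ are symmetric $2k\times2k$ matrices, and $\Lambda_t\succeq0$ for $t<T$. With $\xi\sim\cN(0,I_{2k})$, $b\in\R^k$ and $h\in\R^{2k}$, define functions with values in $(-\infty,\infty]$ by
\begin{align*}
\Phi_T(u,b,h)&=\sup_{v=(x,z)\in\Sigma\times\R^k}\Big\{\E\,\psi(u,x,b+\beta_{T+1}\xi+z)+h\cdot v+v\cdot\Lambda_Tv\Big\},\\
\Phi_t(u,b,h)&=\sup_{w\in\R^{2k}}\Big\{\E\,\Phi_{t+1}\big(u,\ b+\beta_{t+1}\xi,\ h+2\Lambda_tw+(N_{t+1}\xi,0)\big)-w\cdot\Lambda_tw\Big\},\\
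\mathsf P(\sigma,\lambda)&=\E_{U\sim\rho}\Phi_0(U,0,0)-\sum_{t=0}^T\tr(\Lambda_t\Gamma_{t+1})-\sum_{t=1}^{T+1}\tr(N_t\gamma_t^\top).
\end{align*}
Each step is a Gaussian average followed by a Hopf--Lax transform. These correspond to the diffusion term and the squared gradient term of the Parisi equation.

\begin{theorem}\label{thm:formula}
For every finite $T$, we have $\ALG_T=\sup_\sigma\inf_\lambda\mathsf P(\sigma,\lambda)$.
\end{theorem}

\begin{proof}
A \emph{$\sigma$-process} consists of a filtration, an $\F_0$-measurable $U\sim\rho$, a square-integrable $\F_T$-measurable $V=(X,Z)\in\Sigma\times\R^k$, and standard Gaussian vectors $\xi_1,\dots,\xi_{T+1}\in\R^{2k}$. We require $\xi_t$ to be $\F_t$-measurable and independent of $\F_{t-1}$. Put $G_t=\sum_{s\le t}\sigma_s\xi_s$ and $\Psi=\E\,\psi(U,X,B+Z)$. The process is \emph{feasible} if
\begin{equation}\label{eq:feas}
\ip{V_t}{V_t}-\Gamma_{t+1}\succeq0\ \ (t<T),\qquad\ip VV-\Gamma_{T+1}=0,\qquad\ip X{\xi_t}-\gamma_t=0\ \ (t\le T+1).
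\end{equation}
A feasible process satisfies (A1)--(A3). Conversely, every competitor for $\ALG_T$ comes from a feasible process. Indeed, let $\sigma_t$ be the square root of the covariance of $G_t-G_{t-1}$, write this increment as $\sigma_t\xi_t$, and complete $\xi_t$ on $\ker\sigma_t$ by independent Gaussians. Then (A3) gives $\ip X{\xi_t}=\ip C{\xi_t}=\gamma_t$.

Let $m$ be the list of left-hand sides in \eqref{eq:feas}. Let $r$ be the Euclidean distance from $m$ to the cone of feasible lists. The lists $\lambda$ form the dual cone, so $\min_{|\lambda|\le\kappa}\lambda\cdot m=-\kappa r$.

\emph{Step 1: $\mathsf P(\sigma,\lambda)$ is the supremum of $\Psi+\lambda\cdot m$ over $\sigma$-processes.} For $t<T$, since $\Lambda_t\succeq0$,
\[
\E[V_t\cdot\Lambda_tV_t]=\max_{w_t\in L^2(\F_t)}\E[2V\cdot\Lambda_tw_t-w_t\cdot\Lambda_tw_t],
\]
with the maximum at $w_t=V_t$. Also $\ip X{\xi_{T+1}}=0$. Put $h_t=\sum_{s<t}\big(2\Lambda_sw_s+(N_{s+1}\xi_{s+1},0)\big)$. Apart from the two trace sums in $\mathsf P$, the supremum in question is the supremum of
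\[
\E\Big[\psi(U,X,B+Z)+h_T\cdot V+V\cdot\Lambda_TV-\sum_{t<T}w_t\cdot\Lambda_tw_t\Big]
\]
over adapted controls $w_0,\dots,w_{T-1},V$. This is a control problem with state $(U,B_t,h_t)$, and the $\Phi_t$ satisfy its Bellman recursion.

Each $\Phi_t$ is lower semicontinuous and is bounded below by a function of linear growth. Successive conditioning therefore bounds the supremum by $\E\Phi_0(U,0,0)$. For the reverse inequality, restrict the controls to finite sets, where optimal feedback controls exist. As these sets increase to dense subsets, the restricted value functions increase to $\Phi_t$, by monotone convergence and lower semicontinuity.

\emph{Step 2: there is no duality gap.} For fixed $\sigma$, the set of pairs $(\Psi,m)$ is convex, because two $\sigma$-processes can be mixed by an $\F_0$-measurable coin. Sion's minimax theorem gives
\begin{equation}\label{eq:sion}
\inf_{|\lambda|\le\kappa}\mathsf P(\sigma,\lambda)=\sup_{\sigma\text{-processes}}(\Psi-\kappa r).
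\end{equation}
A $\sigma$-process is a certificate with defect at most $K\sqrt k\,r$. For the third condition we use that $\|\Pi X-C\|$ is bounded both by $r$ and by $1+\sqrt2$. By Lemma \ref{lem:round},
\begin{equation}\label{eq:penalty}
\Psi-\kappa r\le\ALG_T+Kk^{3/4}\sqrt r-\kappa r\le\ALG_T+Kk^{3/2}/\kappa.
\end{equation}
Letting $\kappa\to\infty$ shows $\inf_\lambda\mathsf P(\sigma,\lambda)\le\ALG_T$ for every $\sigma$. Conversely, a feasible $\sigma$-process has $\lambda\cdot m\ge0$ for all $\lambda$, so its value is at most $\inf_\lambda\mathsf P(\sigma,\lambda)$.
\end{proof}

\begin{theorem}\label{thm:computable}
There is an algorithm which, given a finite set $\Sigma\subset\mathbb Q^k$, a rational law $\rho$, a procedure for evaluating a function $\psi$ satisfying \eqref{eq:psi} to any precision, and a rational $\eps>0$, computes $\ALG_\infty$ within $\eps$.
\end{theorem}

The proof, in Appendix \ref{app:comp}, restricts every variable in the formula to an explicit compact set.

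\subsection{An application: stable local optima}\label{sec:gap}

The conditions can also be used by hand. Call $x\in\{\pm1\}^n$ \emph{$(\gamma,\delta)$-gapped} if $x_i(Ax)_i\ge\gamma$ for all but $\delta n$ sites. For small $\gamma$ and every $\delta>0$, such states exist with high probability \cite{DGZ23,MSS23}. Huang and Sellke \cite{HS25b} proved that Lipschitz and low-degree algorithms cannot find them. Here is the statement for long iterations.

\begin{theorem}\label{thm:gap}
For every $\gamma>0$ there is $\delta>0$ such that, for large $n$, an algorithm making at most $\delta n$ queries to a GOE matrix finds a $(\gamma,\delta)$-gapped state with probability at most $e^{-\delta n}$.
\end{theorem}

\begin{proof}
We show that, for every $\gamma>0$, the probability $\eps=\Pr(XY<\gamma)$ is bounded below over all laws in $\cR_\infty$ with $X\in\{\pm1\}$. Applied to $\gamma/2$, this gives $\ALG_\infty<0$ for $\psi=-\min(1,(\gamma-xy)_+)$. Theorem \ref{thm:threshold}(i) then finishes the proof.

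Let $b=b(\gamma)\in(0,1)$ be small, and choose $t$ with $\|B-B_t\|^2=b$. Put $p=\|X-X_t\|^2$. By \eqref{eq:tail}, $p\le b$. Since $X=\pm1$, we have $\E|X-X_t|=p$, and so $\E|X-X_t|^{4/3}\le2p$. H\"older's inequality in \eqref{eq:tail}, with $C-C_t$ Gaussian, gives
\[
\|Z-Z_t\|^2\le\|C-C_t\|^2\le Kp^{3/2}\le K\sqrt b\,p.
\]
Let $\mathcal E$ be the event that $XY<\gamma$ or $|Z-Z_t|>\gamma/2$. Then $\Pr(\mathcal E)\le\eps+K\sqrt b\,p/\gamma^2$.

Put $W=B+Z_t$. Given $\F_t$, it is Gaussian with mean $Y_t$ and variance $b$. Outside $\mathcal E$ we have $XW\ge\gamma/2$, so $\Pr(|W|<\gamma/2)\le\Pr(\mathcal E)$. Let $s\in\{\pm1\}$ be the sign of $Y_t$. If $b\le\gamma^2/8$, then for $y\le0$ the conditional density of $sW$ at $y-\gamma/2$ is at most half its value at $y$. Hence $\Pr(sW\le-\gamma/2)\le\Pr(|W|<\gamma/2)$, and
\[
p\le4\Pr(X\ne s)\le4\Pr(\mathcal E)+4\Pr(sW\le-\gamma/2)\le8\Pr(\mathcal E).
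\]
For $b$ small enough it follows that $\Pr(|W|<\gamma/2)\le\Pr(\mathcal E)\le2\eps$. Since $\|Y_t\|\le2$, the left side is at least a positive constant depending only on $b$ and $\gamma$.
\end{proof}

With $n$ queries an algorithm learns $A$, and it can then find a gapped state by exhaustive search. So the linear order in Theorem \ref{thm:query} cannot be improved.

\appendix

\section{Omitted Proofs}\label{app}

\subsection{Proof of Lemma \ref{lem:closed}}\label{app:closed}

Appending a step in which nothing happens shows $\cR_T\subseteq\cR_{T+1}$.

For $\cR_T\subseteq\cR_\infty$, interpolate each increment $G_{t+1}-G_t$ by an independent Brownian bridge, so that $G$ is a Brownian motion with constant covariance rate on $[t,t+1]$. At time $s\in[t,t+1)$, use the $\sigma$-field generated by $\F_t$ and the path up to $s$. Then $G$ is a Gaussian martingale, and
\[
\ip{G_s}{G_s}\preceq\ip{G_{t+1}}{G_{t+1}}\preceq\ip{V_t}{V_t}\preceq\ip{V_s}{V_s}.
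\]
Condition (A3) persists because the bridges are centered and independent of $X-C$. Finally, rescale time to $[0,1]$.

For closedness, let $\mu_j\to\mu$ in $W_2$, with $\mu_j\in\cR_\infty$. Change time in each representation so that $\|G_t\|^2=t\|G\|^2$. By $W_2$ convergence, $|X|^2$ and $|B+Z|^2$ are uniformly integrable in $j$. So is $|G|^2$, since $G$ is Gaussian and bounded in $L^2$. Hence $|V|^2$ and the $|V_t|^2$ are uniformly integrable.

Pass to a subsequential limit in law of $\big(U,V,(V_t,G_t)_{t\in\mathbb Q\cap[0,1]}\big)$. In the limit, let $\F_t$ be generated by $U$ and by the $V_s,G_s$ with $s\le t$ rational. At rational times, the identity $V_t=\E[V\mid\F_t]$, the Gaussian law and independence of the increments, and (A1)--(A3) all pass to the limit. Extend $G_t$ to real times by $L^2$ continuity. The required properties extend with it, because $\ip{V_t}{V_t}$ is increasing in $t$. Hence $\mu\in\cR_\infty$. For finite $T$ the argument is the same, without the change of time. \qed

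\subsection{Proof of Theorem \ref{thm:lip}}\label{app:lip}

We build a certificate by revealing $A$ as a sum of independent pieces. Constants in $O(\cdot)$ may depend on every parameter except $n$. Let $\iota$ be a uniformly random site.

\paragraph{The operators $+$ and $-$ at finite $n$.}
Let $\partial_{ij}$ be the derivative in the direction $E_{ij}+E_{ji}$, where $E_{ij}$ is a matrix unit. For a smooth vector $w=w(A)$, put $w^-_i=\frac1n\sum_j\partial_{ij}w_j$ and $w^+=Aw-w^-$.

Let $A_1,A_2,\dots$ be finitely many independent copies of $A/\sqrt J$, and let $\partial^a_{ij}$ denote the derivative in $A_a$. For a smooth function $w$ of these matrices, put
\[
\mathsf D_a(w)_i=(A_aw)_i-\frac1{Jn}\sum_j\partial^a_{ij}w_j.
\]
If $w$ is a function of $A=A_1+\dots+A_J$, then $w^+=\sum_{a\le J}\mathsf D_a(w)$. Gaussian integration by parts in the $i$-th row of $A_a$ gives
\begin{align}
\E[\mathsf D_a(w)_iF]&=\frac1{Jn}\sum_j\E[w_j\,\partial^a_{ij}F],\label{eq:ibp}\\
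\E\,\mathsf D_a(w)_i^2&\le2\,\E\|w\|^2+\frac2n\sum_l\E\|\partial^a_{il}w\|^2.\label{eq:div}
\end{align}
The second line is the usual bound $\E(\xi\cdot y-\operatorname{div}y)^2\le\E|y|^2+\E\|\nabla y\|_F^2$ for a vector field $y$ of a standard Gaussian vector $\xi$.

Call a sequence $w=w_n$ \emph{regular} if three quantities are bounded in $n$: the supremum of $\|w\|$, the Lipschitz constant of $w$ from $\|\cdot\|_F$ to $\|\cdot\|$, and $\sum_dd^2\,\E\|w^{(d)}\|^2$. Here $w^{(d)}$ is the Hermite component of degree $d$. Regularity is preserved by linear combinations, by integrating out some of the matrices, and by the substitution $A=\sum_{a\le J}A_a$. Each $\partial^a_{ij}$ is $O(\sqrt n)$ times the derivative in one standard Gaussian variable. So a regular $w$ satisfies
\begin{equation}\label{eq:derivs}
\sum_{i,j}\E\|\partial^a_{ij}w\|^2=O(n),\qquad\sum_{i,j,l}\E\|\partial^b_{il}\partial^a_{ij}w\|^2=O(n^2).
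\end{equation}

\begin{claim}\label{claim:clt}
Let the $w_a$ be regular, let $\Xi=\sum_a\mathsf D_a(w_a)$, and suppose that $\frac1J\sum_a\E\|w_a\|^2\to s^2$. Then $\Xi_\iota$ converges in law to $\cN(0,s^2)$, and $\E\,\Xi_\iota^2\to s^2$.
\end{claim}

\begin{proof}
We combine Stein's method with integration by parts, as in \cite{NP09}. Let $\varphi$ be smooth with $|\varphi'|\le1$. By \eqref{eq:ibp},
\[
\E[\Xi_\iota\varphi(\Xi_\iota)]=\frac1{Jn^2}\sum_{a,i,j}\E\big[w_{a,j}\,\varphi'(\Xi_i)\,\partial^a_{ij}\Xi_i\big],\qquad\partial^a_{ij}\Xi_i=(1+1_{i=j})w_{a,j}+\sum_b\mathsf D_b(\partial^a_{ij}w_b)_i.
\]
By the Poincar\'e inequality, $\|w_a\|^2$ has variance $O(1/n)$. So the first term contributes $s^2\,\E\varphi'(\Xi_\iota)+o(1)$. By \eqref{eq:div} and \eqref{eq:derivs}, $\sum_{i,j}\E\,\mathsf D_b(\partial^a_{ij}w_b)_i^2=O(n)$. So, by Cauchy--Schwarz, the second term contributes $O(n^{-1/2})$. Taking $\varphi(y)=y$ gives the second moment. Every limit law then satisfies Stein's identity for $\cN(0,s^2)$.
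\end{proof}

By linearity, the claim gives joint Gaussian limits, and the limiting covariances, for any finite family of such vectors.

\paragraph{Smoothing.}
Let $(\mathsf T_\tau)$ be the Ornstein--Uhlenbeck semigroup, and put $x=\mathsf T_\tau f$. As a function of standard Gaussians, $f$ is $L\sqrt{2/n}$-Lipschitz, and its Jacobian has rank at most $nk$. Hence $\sum_dd\,\E\|f^{(d)}\|^2\le2kL^2$, and $\E\|x-f\|^2\le2kL^2\tau$. The mean profiles of $x$ and $f$ are therefore within $KL\sqrt{k\tau}+o(1)$ of each other.

The columns of $x$ are regular. So are those of $x^-$. Indeed, with $r=e^{-\tau}$ and an independent GOE matrix $A'$, integration by parts gives
\[
x^-=\frac r{\sqrt{1-r^2}}\,\E_{A'}\big[A'f(rA+\sqrt{1-r^2}A')\big].
\]
This is bounded and Lipschitz because $\E\|A'\|_{\rm op}\le K$. The Hermite condition follows from $x^-=e^{-\tau/2}\mathsf T_{\tau/2}[(\mathsf T_{\tau/2}f)^-]$.

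\paragraph{The certificate.}
Write $A=A_1+\dots+A_J$ and $\F_t=\sigma(\iota,A_1,\dots,A_t)$. Put $w=(x,x^-)$ and $w_t=\E[w\mid A_1,\dots,A_t]$. Let $U=u_\iota$, let $V=(X,Z)$ be row $\iota$ of $w$, and let
\[
G_t=\E[(w^+)_\iota\mid\F_t]=\sum_{a\le t}\mathsf D_a(w_t)_\iota.
\]
Then $(U,X,B+Z)$ has law $\E\prof(x)$. Given any subsequence, pass to a further one along which all the relevant second moments converge. Claim \ref{claim:clt} and \eqref{eq:ibp} give
\[
\ip{G_t}{G_t}=\tfrac tJ\ip{V_t}{V_t}+o(1),\qquad\ip C{G_t}=\tfrac tJ\ip Z{V_t}+o(1),\qquad\ip X{G_t}=\tfrac tJ\ip Z{V_t}.
\]
Moreover $\|V_t\|^2=\sum_d(t/J)^d\,\E\|w^{(d)}\|^2$. Hence $\|V_{t+1}-V_t\|^2\le K_\tau/J$, where $K_\tau$ does not depend on $J$ or $n$.

It remains to make the increments exactly Gaussian. We use the two-copy argument of \cite{DF84}. Let $D=G_t-G_{t-1}$, with limiting covariance $S$. Let $D'$ be the same vector with $A_t$ replaced by an independent copy. Given $\F_{t-1}$, the vectors $D$ and $D'$ are independent, identically distributed and centered. By the claim, they converge in law to two independent $\cN(0,S)$ vectors. Expanding the square shows that, for every $y$,
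\[
\E\,\Big|\E[e^{\mathrm i\,y\cdot D}\mid\F_{t-1}]-e^{-y\cdot Sy/2}\Big|^2\to0.
\]
So the conditional law of $D$ converges weakly in probability to $\cN(0,S)$. Since $\E|D|^2\to\tr S$, the variables $|D|^2$ are uniformly integrable. The mean squared $W_2$ distance from the conditional law to $\cN(0,S)$ therefore tends to $0$. Using an independent uniform variable added to $\F_t$, we can couple $D$, within $o(1)$ in $L^2$, to a vector whose law given $\F_{t-1}$ is exactly $\cN(0,S)$. The added variables do not change $V_t$.

The new increments have covariances that do not depend on $n$, so $\ip{X-C}{G_t}=o(1)$ implies $\|\Pi X-C\|=o(1)$. We have obtained a $(J-1)$-step certificate with defect $K_\tau/J+o(1)$. By Lemma \ref{lem:real},
\[
\limsup_nW_2(\E\prof(f(A)),\cR_\infty)\le KL\sqrt{k\tau}+K\sqrt{kK_\tau/J}.
\]
Let $J\to\infty$ and then $\tau\to0$.

Finally, suppose that $\prof(f(A))\to\mu$ in probability. Then $W_2(\E\prof(f(A)),\mu)^2\le\E\,W_2(\prof(f(A)),\mu)^2\to0$, because $\|A\|_{\rm op}^2$ is uniformly integrable. Lemma \ref{lem:closed} gives $\mu\in\cR_\infty$. \qed

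\subsection{Proof of Theorem \ref{thm:computable}}\label{app:comp}

By Theorem \ref{thm:threshold}(iii), it suffices to compute $\ALG_T$ for a given finite $T$. Let $\mathsf P^R$ be defined as $\mathsf P$, with the suprema restricted to $|z|\le R$ and $|w|\le R+1$. If $|Z|\le R$, the optimal choice $w_t=V_t$ is still allowed. So the proof of \eqref{eq:sion} gives
\[
p(R,\kappa):=\max_\sigma\min_{|\lambda|\le\kappa}\mathsf P^R(\sigma,\lambda)=\sup\{\Psi-\kappa r\},
\]
where the supremum is over all $\sigma$ and all $\sigma$-processes with $|Z|\le R$. The number $p(R,\kappa)$ is computable. It is obtained by finitely many Gaussian integrals and optimizations over explicit compact sets, applied to functions with explicit growth bounds and local Lipschitz constants. By \eqref{eq:penalty}, $p(R,\kappa)\le\ALG_T+Kk^{3/2}/\kappa$.

For a lower bound we truncate a feasible process, keeping its second moments. Let $1/\theta\ge2$ be an integer. Since $\|Z\|\le1$, there is $j\in\{1,\dots,\theta^{-2}\}$ with
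\[
\E\big[|Z|^2\,;\ \theta^{-j}<|Z|\le\theta^{-j-1}\big]\le\theta^2.
\]
Put $V^\circ=(X,Z1_{|Z|\le\theta^{-j}})$ and $S=(0,Z1_{|Z|>\theta^{-j-1}})$. Then $|V^\circ_t|\le2\theta^{-j}$ and $\E|S_t|\le\theta^{j+1}$. Hence, up to an error $K\theta$ in Frobenius norm,
\[
\ip{V_t}{V_t}=\ip{V^\circ_t}{V^\circ_t}+\ip{S_t}{S_t}.
\]
Also $\ip{S_t}{S_t}\preceq\ip SS$, with equality at $t=T$.

Let $S'=\theta^{-1}\chi\,\ip SS^{1/2}\varsigma$, where $\chi$ is Bernoulli with mean $\theta^2$ and $\varsigma$ is a vector of $2k$ uniform signs. Take these independent of everything else, and add them to $\F_0$. Then $S'$ is centered, its first $k$ coordinates vanish, and
\[
\ip{S'}{S'}=\ip SS,\qquad|S'|\le\sqrt{2k}/\theta,\qquad\E|S'|\le\theta.
\]
Replace $V$ by $V^\circ+S'$. The new process has the same $X$, has $r\le K\sqrt{T+1}\,\theta$, and has $|Z|\le R:=\theta^{-1/\theta^2}+2k/\theta$. The variable $Z$ has moved by at most $2\theta$ in $L^1$, so $\Psi$ has changed by at most $2\theta$. Therefore
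\[
\ALG_T-\big(2+K\kappa\sqrt{T+1}\big)\theta\ \le\ p(R,\kappa)\ \le\ \ALG_T+Kk^{3/2}/\kappa.
\]
Choosing first $\kappa$ and then $\theta$ gives any desired precision. \qed

\end{document}
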